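\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\CU}{\mathrm{CU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tG}{\widetilde G}
\newcommand{\tU}{\widetilde U}
\newcommand{\om}[1]{{}^{\omega}\!#1}

\begin{document}
\title[Self-dual normal integral bases]{Self-dual normal integral bases and the spin invariant of a torsor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which Galois extensions of number fields have a self-dual normal integral basis, with no restriction on the Galois group. Apart from elementary conditions and the existence of a normal integral basis, there is exactly one obstruction, which comes from second Stiefel--Whitney classes. For example, an unramified $A_5$-extension of a non-totally real field has such a basis if and only if it embeds in an unramified $SL_2(\mathbb F_5)$-extension. The criterion follows from a classification of the trace forms of torsors over finite flat group schemes which may have even order.

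We also prove an integral Hasse principle for $G$-trace forms which allows wild ramification, and we show that it holds precisely when $G$ is perfect and its orthogonal representations lift to spin groups. Finally, we disprove the conjecture of Cassou-Nogu\`es and Taylor that local Hopf orders have the Swan property: it fails for every non-abelian $p$-group.
\end{abstract}

\section{Introduction}

\subsection{Notation}
Let $K$ be a number field with ring of integers $R$ and let $G$ be a finite group. We consider a finite flat group scheme $\mathcal G=\mathrm{Spec}(A)$ over $R$ whose generic fiber is the constant group $G$. The dual $\Lambda=A^D$ is a Hopf order in $K[G]$ which contains $R[G]$ and is stable under the involution $\bar g=g^{-1}$. By a \emph{torsor} we mean the algebra $B$ of a $\mathcal G$-torsor over $R$. It is a locally free $\Lambda$-module and carries the trace form $\Tr$. Isometries are always required to be $G$-equivariant. (In \cite{CT} the trace form is multiplied by a constant independent of $B$, which does not affect the existence of isometries.)

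If $\mathcal G$ is constant, so that $\Lambda=R[G]$, the torsors are the rings of integers of the $G$-Galois algebras which are unramified at the finite places. In this case $(B,\Tr)\simeq(A,\Tr)$ means that $B$ has a \emph{self-dual normal integral basis}, that is, an orthonormal $R$-basis of the form $(gb)_{g\in G}$. A Galois algebra will be called \emph{unramified} if it is unramified at the finite places and split at the real places.

Suppose that $G^{ab}$ has odd order. Pull back to $G$ the product of the spin covers of its absolutely irreducible orthogonal representations, and let $\tG$ be the subgroup generated by the elements of odd order. We obtain a central extension
\[
1\to Z\to\tG\to G\to1
\]
in which $Z$ is an elementary abelian $2$-group. We say that $G$ is \emph{spin} if $Z=1$; equivalently, all these representations lift to spin groups. Groups whose Schur multiplier has odd order are spin, for instance $SL_2(\mathbb F_q)$ for odd $q$, $M_{24}$ and the Monster. The groups $A_n$ with $n\geq4$ are not spin.

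In Section 5 we attach to a torsor $B$ a \emph{spin invariant} $w(B)$ in an id\`elic group $W(K,Z)$. For constant $\mathcal G$ it is the obstruction to embedding $B_K$ in an unramified $\tG$-Galois algebra. Spinor norms give a homomorphism
\[
\sigma:W(K,Z)\to\CU(\Lambda)
\]
to the unitary classgroup of $\Lambda$, and $\sigma$ does not depend on $B$.

\subsection{Results}
Over fields the theory is well developed. Bayer-Fluckiger and Lenstra \cite{BL} proved that self-dual normal bases exist in odd degree. For even degree there is the work of Bayer-Fluckiger and Serre \cite{BS}, and Serre's solution in characteristic two \cite{Se3}. Over number fields, Bayer-Fluckiger, Parimala and Serre \cite{BPS} proved the Hasse principle for $G$-trace forms, and the local conditions were made explicit in \cite{BP}.

Over rings the known results concern mainly abelian groups and groups of odd order. For abelian groups of odd order, a Galois extension of rings with a normal basis has a self-dual one. This is due to Kersten and Michali\v cek \cite{KM} in the cyclic case and to Mazur \cite{Ma} in general, and Mazur asked about non-abelian groups. Cassou-Nogu\`es and Taylor \cite{CT} extended the abelian result to torsors over rings of integers. For non-abelian $G$ of odd order and $K$ not totally real, they proved that $(B,\Tr)^{\perp4}\simeq(A,\Tr)^{\perp4}$ when $B$ is free.

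Our first theorem treats all finite groups.

\begin{thm}\label{A}
A Galois extension $N/K$ of number fields with group $G\neq1$ has a self-dual normal integral basis if and only if:
\begin{enumerate}
\item $K$ is not totally real, $N/K$ is unramified, and $G^{ab}$ has odd order;
\item $N/K$ has a normal integral basis;
\item $\sigma(w(O_N))=1$.
\end{enumerate}
Assume (1). Then (2) always holds when $G$ is perfect, and (3) holds whenever $N$ embeds in an unramified $\tG$-Galois algebra, in particular when $G$ is spin.
\end{thm}

We do not compute the kernel of $\sigma$ in general. For the following class of groups we show that it is trivial, so that (3) becomes an embedding problem.

\begin{thm}\label{B}
Suppose that $N/K$ satisfies (1) and that the Sylow $2$-subgroups of $G$ are abelian. Then (3) holds if and only if, for every central extension $G'$ of $G$ by $\Z/2$, the field $N$ embeds in an unramified $G'$-Galois algebra.

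In particular, let $q\geq5$ with $q\equiv\pm3\bmod8$. An unramified $PSL_2(\mathbb F_q)$-extension of a non-totally real number field has a self-dual normal integral basis if and only if it embeds in an unramified $SL_2(\mathbb F_q)$-extension.
\end{thm}

Theorem \ref{A} is deduced from a classification of trace forms. We work under the following assumption, whose last part is automatic if $\mathcal G$ is constant or of odd order.

\medskip
\noindent\textbf{Hypothesis (H).} \emph{$K$ is not totally real, $G^{ab}$ has odd order, and $\mathcal G$ is \'etale at the primes above $2$.}

\begin{thm}\label{C}
Assume (H), and let $B$ and $B'$ be torsors which are split at the real places. Their trace forms are isometric over $K$ and over every completion of $R$. They are isometric over $R$ if and only if $B\simeq B'$ as $\Lambda$-modules and $\sigma(w(B))=\sigma(w(B'))$.
\end{thm}

When $G$ has odd order we have $Z=1$, and so the multiples in \cite{CT} can be removed. For groups of even order the spin obstruction occurs whenever it can.

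\begin{thm}\label{D}
Suppose that $G^{ab}$ has odd order and that $G$ is not spin. Over infinitely many totally imaginary number fields there is an unramified $G$-Galois algebra which has a normal integral basis but no self-dual one. If $G$ is perfect, this algebra can be taken to be a field.
\end{thm}

Next we give an integral counterpart of the Hasse principle of \cite{BPS}, with arbitrary ramification. Call two $G$-Galois algebras over $K$ \emph{equally ramified} if their completions are isomorphic $G$-algebras at each place, finite or real, where one of them ramifies.

\begin{thm}\label{E}
For a finite group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ is perfect and spin.
\item If $L$ and $L'$ are equally ramified $G$-Galois algebras over a non-totally real number field, then $(O_L,\Tr)\simeq(O_{L'},\Tr)$.
\item Every unramified $G$-Galois algebra over a non-totally real number field has a self-dual normal integral basis.
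\end{enumerate}
If $G$ satisfies (1) and is simple, the conclusion of (2) holds over any number field, including $\mathbb Q$, provided that $L$ is not totally real.
\end{thm}

Finally, let $K$ be a finite extension of $\mathbb Q_p$. A Hopf order $\Lambda$ in $K[G]$ has the \emph{Swan property} if $\varphi_\Lambda:G_0(\Lambda)\to G_0(K[G])$ is an isomorphism. This holds for group rings by Swan's theorem, and for abelian $G$ and large $K$ by a theorem of Jensen and Larson (see \cite[Section 4]{CT}). Conjecture 1.14 of \cite{CT} asserts that it always holds.

\begin{thm}\label{F}
Let $G$ be a non-abelian $p$-group and let $K/\mathbb Q_p$ be a finite splitting field of $G$. Then $K[G]$ contains a Hopf order which does not have the Swan property.
\end{thm}

\subsection{Methods}
As in \cite{CT}, we describe a genus of forms by double cosets and apply strong approximation. For groups of even order the unitary group has orthogonal factors, so spinor norms must be computed together with determinants. The difficulty lies at the primes above $2$, where the unitary group scheme of $R[G]$ is not smooth.

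We replace the spin cover of the unitary group by a smooth integral model, and show that $\tG$ lies in its neutral component. For this we adapt Serre's observation \cite[(1.4.15)]{Se3} that squares in a unitary group lie in the neutral component. Lang's theorem then produces local self-dual bases with controlled spinor norms. It also replaces the fixed point theorems for determinants used in \cite{CT}, so that no condition on the ramification of $K$ is needed.

The link between trace forms and second Stiefel--Whitney classes goes back to Serre \cite{Se1} and Fr\"ohlich \cite{Fr}, and to \cite{EKV} over Dedekind schemes. Spinor genera of integral trace forms, without a group action, were studied in \cite{MS}. For Theorem \ref{D} we combine genus theory with the specialization of covers of curves, a method used for instance in \cite{BCG} to construct unramified extensions.

\subsection{Structure of paper}
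Section 2 introduces resolvends and the unitary classgroup. Section 3 contains the local theory. In Section 4 we compare isometry with isomorphism of modules, and in Section 5 we compute the unitary class in terms of the spin invariant. Theorems \ref{A}--\ref{E} are proved in Section 6, and Theorem \ref{F} in Section 7.

\section{Basic notions and preliminary results}

We write $F^c$ for an algebraic closure of a field $F$ and $\Omega_F$ for its absolute Galois group. We fix embeddings $K^c\to K_v^c$ and put $\Omega_v=\Omega_{K_v}$. The integral closures of $R$ and $R_v$ are denoted by $R^c$ and $R_v^c$. We let $\A$ be the ring of finite ad\`eles of $K$ and put $\Lambda_\A=\prod_v\Lambda_v$.

\subsection{Resolvends}
Let $B$ be a torsor and choose a point $\xi:B\to R^c$. There is a homomorphism $\rho:\Omega_K\to G$ with $\omega\circ\xi=\xi\circ\rho(\omega)$. The resolvend map $b\mapsto\sum_g\xi(gb)g^{-1}$ identifies $B_K$, as a left $K[G]$-module, with
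\[
\{y\in K^c[G]\mid\om y=y\rho(\omega)\text{ for all }\omega\in\Omega_K\}.
\]
Under this identification $\Tr(y,y')$ is the coefficient of $1$ in $y\bar y'$. The same description applies to any $G$-Galois algebra over $K$.

The resolvends of $A$ form the lattice $\mathfrak i\Lambda$, for an ideal $\mathfrak i$ of $R$ \cite[Propositions 2.2, 2.3]{CT}. Since $\xi$ trivializes $B$ over $R^c$, the resolvends of $B$ form the lattice $\mathfrak iM$, where
\begin{equation}\label{M}
M=\{y\in R^c\otimes\Lambda\mid\om y=y\rho(\omega)\},\qquad R^c\otimes_RM=R^c\otimes_R\Lambda .
\end{equation}
There is a similar description of each $B_v$, with a lattice $M_v$.

Let $U$ be the algebraic group over $K$ defined by $U(F)=\{u\in F[G]\mid u\bar u=1\}$. We write $U(\Lambda_v)=U(K_v)\cap\Lambda_v$, and similarly for other coefficient rings.

\begin{definition}
A \emph{unitary resolvend} for $B$ over $F=K$ or $K_v$ is an element $r\in U(F^c)$ such that $\om r=r\rho(\omega)$ for all $\omega\in\Omega_F$. When $F=K_v$ we call it \emph{integral} if $r\in R_v^c\otimes\Lambda$.
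\end{definition}

The isometries $A_F\to B_F$ are the right multiplications by unitary resolvends. By \eqref{M}, such an isometry maps $A_v$ onto $B_v$ exactly when $r$ is integral.

\subsection{The unitary group and its spin cover}
We use the following theorems on a semisimple simply connected $K$-group $H$; see \cite[Theorems 6.4, 6.6, 7.12]{PR}.
\begin{itemize}
\item[(K1)] $H^1(K_v,H)=1$ for every finite $v$.
\item[(K2)] The map $H^1(K,H)\to\prod_{v\text{ real}}H^1(K_v,H)$ is injective.
\item[(K3)] $H(K)$ is dense in $H(\A)$ if each almost $K$-simple factor of $H$ is non-compact at some infinite place. This holds if $K$ has a complex place.
\end{itemize}

From now until the end of Section 5 we assume that $G^{ab}$ has odd order. Then $G$ is generated by its elements of odd order. Its orthogonal representations have trivial determinant, so the non-trivial absolutely irreducible ones have degree at least $3$.

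The Wedderburn decomposition gives
\[
U=\{\pm1\}\times U_o\times U_s\times U_u .
\]
The factors correspond to the trivial character, the other orthogonal characters, the symplectic characters and the non-real characters. Over $K^c$ the last three are products of groups $O_n$ with $n\geq3$, $Sp_{2n}$ and $GL_n$ respectively. The neutral component $U^0$ contains $G$.

Let $\tU\to U^0$ be the cover obtained by replacing each special orthogonal factor by its spin group. Its kernel $\mu$ is central, and is a product of Weil restrictions of $\mu_2$. The reduced norm on $U_u$ gives a homomorphism $\Det:U\to T$, where $T$ is a product of Weil restrictions of norm one tori of quadratic \'etale algebras. We have an exact sequence
\begin{equation}\label{S}
1\to S\to\tU\xrightarrow{\ \Det\ }T\to1
\end{equation}
in which $S$ is semisimple and simply connected, and $\mu\subset S$. Let $\theta:U^0(F)\to H^1(F,\mu)$ be the connecting homomorphism, that is, the spinor norm, and put
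\[
\nu=(\Det,\theta):U^0(F)\to T(F)\times H^1(F,\mu).
\]
The kernel of $\nu$ is the image of $S(F)$.

An element of odd order of $G$ has a unique lift of odd order to $\tU(K^c)$, and by uniqueness this lift is rational. These lifts generate the group $\tG\subset\tU(K)$ of the introduction, and $Z=\tG\cap\mu(K)$. Since $\tG$ is generated by elements of odd order, we have
\begin{equation}\label{Z}
Z\subset[\tG,\tG]\subset S(K),\qquad\tG^{ab}=G^{ab}.
\end{equation}

\begin{lem}\label{glob}
\begin{enumerate}
\item For finite $v$, the map $\nu$ is surjective on $U^0(K_v)$. Moreover $\nu$ kills the commutators of $U(K_v)$, and $\theta$ kills the squares of $U(K_v)$.
\item $\nu(U^0(K))$ contains every pair $(t,a)$ such that $a$ is trivial at the real places.
\item If a homomorphism $\tilde\rho:\Omega_K\to\tG$ is trivial at the real places, there is $\tilde r\in\tU(K^c)$ with $\om{\tilde r}=\tilde r\tilde\rho(\omega)$.
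\end{enumerate}
\end{lem}
\begin{proof}
(1) Surjectivity follows from (K1). Consider an orthogonal factor. If its simple algebra is split, the spinor norm extends to a homomorphism from the full orthogonal group to a group of exponent $2$. If it is not split, every rational isometry is proper \cite[2.6]{Kn}. This proves the other assertions.

(2) For real $v$ the group $U_u(K_v)$ is a product of compact unitary groups, so $\tU(K_v)\to T(K_v)$ is onto. By (K2), the fiber of $\tU$ above $t$ has a rational point, which gives $(t,1)$. Again by (K2), $a$ becomes trivial in $H^1(K,S)$, which gives $(1,a)$.

(3) The class of $\Det\circ\tilde\rho$ has odd order, while $H^1(K,T)$ is killed by $2$. So the class of $\tilde\rho$ in $H^1(K,\tU)$ comes from $H^1(K,S)$. For real $v$ the map $H^1(K_v,S)\to H^1(K_v,\tU)$ has trivial kernel, by the surjectivity just noted. Now apply (K2).
\end{proof}

\subsection{The unitary classgroup}
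We put
\[
\CU(\Lambda)=U(\Lambda_\A)\backslash U(\A)/U(K),
\]
and write $[x]$ for the double coset of $x$. This is a finite set \cite[Theorem 5.1]{PR}.

\begin{prop}\label{group}
If $K$ is not totally real, then $\CU(\Lambda)$ is an abelian quotient group of $U(\A)$. For $x\in U^0(\A)$, the class $[x]$ depends only on the elements $\nu(x_v)$.
\end{prop}
\begin{proof}
Let $S'$ be the image of $S(\A)$ in $U(\A)$. As $S\to U$ is finite, $S'$ consists of the $x\in U^0(\A)$ with $\nu(x_v)=1$ for all $v$. By Lemma \ref{glob}(1) it contains all commutators.

For $x\in U(\A)$, the inverse image $Y$ of $x^{-1}U(\Lambda_\A)x$ in $S(\A)$ is an open subgroup. By (K3) we have $S(\A)=Y\cdot S(K)$, whence $xS'\subset U(\Lambda_\A)xU(K)$. The double cosets are therefore the cosets of the normal subgroup $U(\Lambda_\A)S'U(K)$.
\end{proof}

Suppose that $B$ has a unitary resolvend $r_0$ over $K$ and an integral unitary resolvend $r_v$ at each finite $v$. Then $x=(r_vr_0^{-1})_v$ lies in $U(\A)$, and we define the \emph{unitary class} $\phi(B)=[x]$. Right multiplication by $r_0^{-1}$ maps $B$ isometrically onto the lattice in $K[G]$ with completions $\mathfrak i\Lambda_vx_v$. Hence, for two such torsors,
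\begin{equation}\label{dict}
\begin{aligned}
(B,\Tr)\simeq(B',\Tr)&\iff\phi(B)=\phi(B'),\\
B\simeq B'\text{ as $\Lambda$-modules}&\iff x'\in\Lambda_\A^\times\,x\,K[G]^\times .
\end{aligned}
\end{equation}

\section{The local case}

In this section $v$ is a finite place above $p$. We write $F=K_v$ and $O=R_v$, with maximal ideal $\mathfrak p$ and residue field $k$. Let $F^{nr}$ be the maximal unramified extension of $F$, with valuation ring $O^{nr}$ and Galois group $\Gamma$. We assume that $\Lambda_v=O[G]$ if $p=2$, which is the last part of (H).

\subsection{Neutral components}
Let $H$ be either $\tU$ or $S$. A point of $H(F^{nr})$ will be called integral if its image in $U$ lies in $O^{nr}\otimes\Lambda$.

\begin{lem}\label{lang}
There is a smooth $O$-model $\mathcal H^0$ of $H$ with connected fibers such that the points of $H^\circ:=\mathcal H^0(O^{nr})$ are integral and the following hold.
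\begin{enumerate}
\item Every continuous cocycle $\Gamma\to H^\circ$ has the form $\omega\mapsto y^{-1}\,\om y$ with $y\in H^\circ$.
\item Let $X$ be a smooth $O$-scheme with geometrically connected special fiber and let $j:X_F\to H$ be a morphism. If $j(X(O^{nr}))$ consists of integral points and contains $1$, then it lies in $H^\circ$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $H\to U$ is finite, the integral points form a bounded $\Gamma$-stable subgroup of $H(F^{nr})$. It stabilizes a $\Gamma$-stable lattice in a faithful representation of $H$, and this lattice descends to an $O$-lattice $E$. The $O^{nr}$-points of the schematic closure of $H$ in $GL(E)\times GL_1(\Lambda_v)$ are exactly the integral points. Its group smoothening \cite[7.1, Theorem 5]{BLR} is a smooth affine model $\mathcal H$ with the same $O^{nr}$-points. Let $\mathcal H^0$ be the neutral component of $\mathcal H$.

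By Lang's theorem and Hensel's lemma, every $\mathcal H^0$-torsor over $O$ is trivial. This gives (1).

A function on the generic fiber of a smooth $O$-scheme which takes integral values on all $O^{nr}$-points is integral \cite[1.7]{BT}. So in (2) the morphism $j$ extends to $X\to\mathcal H$. The image of the special fiber is connected and contains $1$, so it lies in $\mathcal H^0$.
\end{proof}

\begin{lem}\label{key}
We have $\tG\subset\tU^\circ$ and $[\tU^\circ,\tU^\circ]\subset S^\circ$. In particular $[\tG,\tG]\subset S^\circ$.
\end{lem}
\begin{proof}
Since $\mu$ is central of exponent $2$, squaring on $\tU$ factors through a morphism of varieties $s:U^0\to\tU$. Let $g\in G$ have odd order, and let $X$ be the scheme of units of the commutative algebra $O[\langle g\rangle]$. It is open in an affine space. The morphism $y\mapsto y\bar y^{-1}$ maps $X_F$ to $U$, and hence to $U^0$. Lemma \ref{lang}(2) applies to $j(y)=s(y\bar y^{-1})$.

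Write $g=h^4$ with $h\in\langle g\rangle$. Then $j(h)=s(h^2)$ is the lift of $g$ of odd order, so this lift lies in $\tU^\circ$. This proves the first inclusion. For the second, apply Lemma \ref{lang}(2) to the commutator morphism $\tU\times\tU\to S$, taking for $X$ the square of the model of $\tU$.
\end{proof}

\begin{cor}\label{unr}
If $a\in H^1(F,Z)$ is unramified, there is $u\in U(\Lambda_v)\cap U^0(F)$ with $\nu(u)=(1,a)$.
\end{cor}
\begin{proof}
By \eqref{Z} and Lemma \ref{key} we have $Z\subset S^\circ$. So $a(\omega)=y^{-1}\,\om y$ with $y\in S^\circ$, and we let $u$ be the image of $y$.
\end{proof}

\subsection{Local resolvends}
Let $P=\{g\in G\mid g\equiv1\bmod\mathfrak p\Lambda_v\}$. This is a normal $p$-subgroup of $G$, and it is trivial if $\Lambda_v=O[G]$. In particular it has odd order, so it lifts uniquely to a normal subgroup $\widetilde P$ of $\tG$.

Let $B$ be a torsor and let $\mathfrak m$ be the maximal ideal of $R_v^c$. If $\omega$ lies in the inertia group, then $y\rho(\omega)=\om y\equiv y\bmod\mathfrak m$ for all $y\in M_v$. By \eqref{M} it follows that $\rho(\omega)\in P$.

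\begin{definition}
A lift $\tilde\rho_v:\Omega_v\to\tG$ of $\rho|_{\Omega_v}$ is \emph{admissible} if it maps the inertia group into $\widetilde P$.
\end{definition}

The group $\tG$ is the fiber product of $G$ and $\tG/\widetilde P$ over $G/P$, and unramified homomorphisms can always be lifted. So admissible lifts exist, and any two differ by an unramified homomorphism $\Omega_v\to Z$. We let $e$ be the exponent of the image of $\rho$ in $G^{ab}$.

\begin{prop}\label{local}
Let $\tilde\rho_v$ be an admissible lift.
\begin{enumerate}
\item There is $\tilde r\in\tU(F^c)$ with $\om{\tilde r}=\tilde r\tilde\rho_v(\omega)$ whose image $r$ in $U$ is an integral unitary resolvend.
\item For this $r$ there are an odd multiple $m_v$ of $e$ and an element $u\in U(\Lambda_v)\cap U^0(F)$ such that $\nu(u)=(\Det(r)^{m_v},1)$. If $P=1$ we may take $m_v=e$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1.} Suppose that $\tilde\rho_v$ is unramified, as it is when $P=1$. By Lemma \ref{key} it is a cocycle with values in $\tU^\circ$, and Lemma \ref{lang}(1) gives $\tilde r\in\tU^\circ$. Consider the cocycle
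\[
\omega\mapsto\tilde r^{-e}\cdot\om{(\tilde r^{e})}=\tilde r^{-e}\bigl(\tilde r\tilde\rho_v(\omega)\bigr)^e .
\]
Since $\tilde\rho_v(\omega)^e\in[\tG,\tG]$, its values lie in $[\tU^\circ,\tU^\circ]\subset S^\circ$. It therefore equals $y^{-1}\,\om y$ for some $y\in S^\circ$. Then $\tilde r^ey^{-1}$ is an integral point of $\tU(F)$, and its image $u$ satisfies $\nu(u)=(\Det(r)^e,1)$.

\textbf{Step 2.} Now let $P\ne1$, so that $p$ is odd. Let $\tilde\rho'$ be the unramified homomorphism which agrees with $\tilde\rho_v$ on one lift of Frobenius, and let $\rho'$ be its image in $G$. Then $\tilde\rho_v\equiv\tilde\rho'\bmod\widetilde P$. Step 1, applied to $\tilde\rho'$, gives elements $\tilde r'$ and $r'$.

By \eqref{M}, the reduction of $M_v$ modulo $\mathfrak m$ is a $k$-structure on $k^c\otimes\Lambda$. It is therefore the full set of solutions of $\om y=y\rho(\omega)$ in $k^c\otimes\Lambda$. As $\rho\equiv\rho'\bmod\mathfrak m$, there is $b\in M_v$ with $b\equiv r'\bmod\mathfrak m$. The element $h=b\bar b$ is self-adjoint and lies in $1+\mathfrak p\Lambda_v$. Define $h^{-1/2}$ by the binomial series. Then $r=h^{-1/2}b$ is an integral unitary resolvend, and $y=rr'^{-1}$ lies in
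\[
U_1=\{y\in U(R_v^c\otimes\Lambda)\mid y\equiv1\bmod\mathfrak m\}.
\]

The group $U_1$ is an increasing union of pro-$p$ groups. Hence it lies in $U^0$, and by the Schur--Zassenhaus theorem there is a unique homomorphic section $y\mapsto y^\sharp$ of $\tU\to U^0$ over $U_1$. By uniqueness, this section commutes with $\Omega_v$ and with conjugation by $r'$, and it maps $P$ onto $\widetilde P$. Put $\tilde r=y^\sharp\tilde r'$. Then
\[
\tilde r^{-1}\,\om{\tilde r}=\bigl(r'^{-1}y^{-1}\,\om y\,r'\bigr)^\sharp\tilde\rho'(\omega)=\bigl(\rho(\omega)\rho'(\omega)^{-1}\bigr)^\sharp\tilde\rho'(\omega)=\tilde\rho_v(\omega),
\]
which proves (1).

Both $\Det(r)^e$ and $\Det(r')^e$ are fixed by $\Omega_v$. So $t=\Det(y)^e$ lies in $T(F)$, and $t^{p^n}\to1$. The subgroup $\Det(U_u(F)\cap U(\Lambda_v))$ of $T(F)$ is open, so it contains $t^{p^n}$ for some $n$. Together with Step 1, this proves (2) with $m_v=ep^n$.
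\end{proof}

\begin{rem}
Some assumption at $2$ is needed here. Take $\mathcal G=\mu_2^2\rtimes\Z/3$ over $\Z_2$, with generic fiber $A_4$. The torsor with Kummer parameters $(-1,-1,1)$ has no self-dual normal basis even over $\mathbb Q_2$, because $\langle-1,-1,1\rangle\not\simeq\langle1,1,1\rangle$.
\end{rem}

\section{Unitary determinants}

In this section and the next we assume (H). We show that the module structure of a torsor determines the odd part of its unitary class.

The homomorphism $\Det:U(\A)\to T(\A)$ is open and surjective, by (K1) and Lang's theorem. Using Lemma \ref{glob}(2), we obtain a surjection
\begin{equation}\label{Cprime}
\CU(\Lambda)\to C:=T(\A)/\,T(K)\Det(U(\Lambda_\A)).
\end{equation}
A class in its kernel is represented by an $x$ with $\Det(x)=1$, and then $\nu(x^2)=1$. So the kernel is killed by $2$.

For a unit $u$ of $F[G]$, let $\mathrm{nr}(u)$ be its reduced norm in the non-real components, and put $\delta(u)=\mathrm{nr}(u)/\overline{\mathrm{nr}(u)}\in T(F)$. If $u$ is unitary, then $\delta(u)=\Det(u)^2$.

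\begin{lem}\label{odd}
For $u\in\Lambda_v^\times$, the class of $\delta(u)$ in $C$ has $2$-power order.
\end{lem}
\begin{proof}
Let $f(u)$ be the odd part of this class. Then $f$ is a continuous homomorphism to a finite abelian group of odd order. It satisfies $f(\bar u)=f(u)^{-1}$, and it kills the unitary and the self-adjoint units.

Let $J$ be the radical of $\Lambda_v$. If $p=2$, then $1+J$ is a pro-$2$ group. If $p$ is odd, any $u\in1+J$ is the product of the unitary element $u(\bar uu)^{-1/2}$ and the self-adjoint element $(\bar uu)^{1/2}$. In both cases $f(1+J)=1$.

Now $\Lambda_v/J$ is a product of matrix algebras over finite fields; let $\mathfrak z$ be its center. The determinant on a group $GL_n(\mathbb F_q)$ has the commutator subgroup as its kernel, except for $GL_2(\mathbb F_2)$, whose abelianization has order $2$. So $f$ factors through the determinant, and gives a homomorphism $f'$ on $\mathfrak z^\times$ with $f'(z)^2=f'(z/\bar z)$.

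It therefore suffices to prove that $f'(z)=1$ in the following case. The element $z$ satisfies $z\bar z=1$ and is supported on one indecomposable factor $\mathfrak a$ of the algebra with involution $\Lambda_v/J$, and the involution is non-trivial on the center $\mathfrak z_0$ of $\mathfrak a$. Since $f'(-1)=1$, we may also assume that $1+z$ is invertible in $\mathfrak z_0$. We shall find a unitary element of $\Lambda_v$ whose reduction has determinant $z$.

A non-degenerate hermitian space has an anisotropic line, so $\mathfrak a$ contains a self-adjoint idempotent $\eta_0$ of rank one, with $\eta_0\mathfrak a\eta_0\simeq\mathfrak z_0$. Choose any lift $x$ of $\eta_0$ to $\Lambda_v$. Lifting idempotents in the commutative ring $R_v[x\bar x]$ gives a self-adjoint idempotent $\eta\in\Lambda_v$ above $\eta_0$.

We claim that $\eta=t+\bar t$ for some $t\in\Lambda_v$. This is clear if $p$ is odd. If $p=2$, write $\eta=\sum\eta_gg\in R_v[G]$. Its augmentation is $0$, because $\mathfrak a$ is not the factor belonging to the trivial module. From $\eta=\eta\bar\eta$ we get
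\[
\eta_1=\sum_g\eta_g^2\equiv\Bigl(\sum_g\eta_g\Bigr)^2=0\bmod2 .
\]
For $s$ of order $2$ we get $\eta_s=\sum_g\eta_{sg}\eta_g\equiv0\bmod2$, as the terms occur in equal pairs. This proves the claim.

Replace $t$ by $\eta t\eta$. Its image in $\mathfrak z_0$ has trace $1$, and so does $\tau=z/(1+z)$. By the additive Hilbert 90 we may add to $t$ an element $c-\bar c$, with $c\in\eta\Lambda_v\eta$, so that $t$ reduces to $\tau$. Then $y=t+1-\eta$ is a unit which commutes with $\bar y=1-t$. So $y\bar y^{-1}$ is unitary, and its reduction has determinant $\tau/\bar\tau=z$.
\end{proof}

\begin{prop}\label{two}
Let $x,x'\in U(\A)$. If $x'\in\Lambda_\A^\times\,x\,K[G]^\times$, then $[x'][x]^{-1}$ has $2$-power order in $\CU(\Lambda)$.
\end{prop}
\begin{proof}
Write $x'=uxa$. Then $\Det(x'x^{-1})^2=\delta(u)\delta(a)$, and $\delta(a)\in T(K)$. By Lemma \ref{odd} and continuity, $\delta(u)$ has $2$-power order in $C$. Since the kernel of \eqref{Cprime} is killed by $2$, the result follows.
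\end{proof}

\section{The spin invariant}

\subsection{Definitions}
Let $H^1_{nr}(K_v,Z)$ be the group of unramified classes, and let $H^1_+(K,Z)$ be the group of global classes which are trivial at the real places. With $v$ running over the finite places, and the product restricted with respect to the unramified classes, we define
\[
W(K,Z)=\frac{\prod'_vH^1(K_v,Z)}{H^1_+(K,Z)\cdot\prod_vH^1_{nr}(K_v,Z)} .
\]

Let $B$ be a torsor which is split at the real places. Then $\rho$ lifts to $\tG$ over every completion of $K$. The map $H^2(K,Z)\to\prod_vH^2(K_v,Z)$, taken over all places, is injective, so $\rho$ has a global lift $\tilde\rho$. After twisting by a homomorphism $\Omega_K\to Z$, we may suppose that $\tilde\rho$ is trivial at the real places. Choose admissible lifts $\tilde\rho_v$ and put
\[
a_v=\tilde\rho_v\tilde\rho^{-1}\in H^1(K_v,Z).
\]

\begin{definition}
The \emph{spin invariant} $w(B)$ is the class of $(a_v)$ in $W(K,Z)$.
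\end{definition}

It does not depend on the choices made. It vanishes if and only if $\rho$ has a lift which is trivial at the real places and admissible at all finite places. For constant $\mathcal G$ this means an unramified lift.

For any $(a_v)$ in the restricted product, Lemma \ref{glob}(1) and Corollary \ref{unr} give $y\in U^0(\A)$ with $\nu(y_v)=(1,a_v)$ for all $v$. By Proposition \ref{group}, the class $[y]$ depends only on $(a_v)$. It is trivial if all the $a_v$ are unramified, by Corollary \ref{unr}. It is also trivial if $(a_v)$ comes from $H^1_+(K,Z)$, by Lemma \ref{glob}(2). Thus $(a_v)\mapsto[y]$ defines a homomorphism
\[
\sigma:W(K,Z)\to\CU(\Lambda).
\]

\subsection{Computation of the unitary class}

\begin{thm}\label{formula}
Let $B$ be a torsor which is split at the real places. Then $\phi(B)$ is defined, and there is an odd integer $m$ such that
\[
\phi(B)^m=\sigma(w(B)).
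\]
If $\mathcal G$ is constant, we may take for $m$ the exponent $e$ of the image of $\rho$ in $G^{ab}$.
\end{thm}
\begin{proof}
Lemma \ref{glob}(3) gives $\tilde r_0$ for $\tilde\rho$, and Proposition \ref{local} gives $\tilde r_v$ for $\tilde\rho_v$. Their images $r_0$ and $r_v$ are unitary resolvends, and the $r_v$ are integral. So $\phi(B)=[x]$, where $x_v=r_vr_0^{-1}\in U^0(K_v)$.

The lift $\tilde x_v=\tilde r_v\tilde r_0^{-1}$ satisfies $\om{\tilde x_v}=\tilde x_va_v(\omega)$, because $a_v$ takes central values. Hence
\[
\nu(x_v)=\bigl(\Det(r_v)\Det(r_0)^{-1},\,a_v\bigr).
\]
Almost all the integers $m_v$ of Proposition \ref{local} are equal to $e$; let $m$ be their least common multiple. There is $u\in U(\Lambda_\A)$ with $\nu(u_v)=(\Det(r_v)^m,1)$ for all $v$. Moreover $\Det(r_0)^m\in T(K)$, so by Lemma \ref{glob}(2) there is $\gamma\in U^0(K)$ with $\nu(\gamma)=(\Det(r_0)^m,1)$. As $m$ is odd,
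\[
\nu(u_v^{-1}x_v^m\gamma)=(1,a_v)\quad\text{for all }v .
\]
Therefore $[x]^m=\sigma(w(B))$.
\end{proof}

\begin{cor}\label{free}
Suppose in addition that $\mathcal G$ is constant and that $\rho$ takes values in $[G,G]$. Then $B$ has a normal integral basis.
\end{cor}
\begin{proof}
Here $e=1$, so $\phi(B)$ is represented by an element of $U^0(\A)$ with trivial $\Det$. Such an element has reduced norm $1$ in every simple component of $K[G]$. By (K3) for the reduced norm one group of $K[G]$, it lies in $\Lambda_\A^\times K[G]^\times$. Now apply \eqref{dict}.
\end{proof}

\subsection{Detecting the spin invariant}
For the rest of this section $\mathcal G$ is constant. Let $V$ be a quadratic space over $K$ on which $G$ acts by isometries. The action extends to a homomorphism $U\to O(V)$, and we write
\[
\theta_V:U(F)\to F^\times/F^{\times2}=H^1(F,\mu_2)
\]
for its composite with the classical spinor norm. Since $S$ is simply connected, $S\to SO(V)$ lifts to $S\to\Spin(V)$. By restriction we obtain a character $\iota_V:Z\to\{\pm1\}$. Comparing the two connecting homomorphisms, we find that for $y\in U^0(K_v)$ and $a\in H^1(K_v,Z)$,
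\begin{equation}\label{thetaV}
\nu(y)=(1,a)\quad\Longrightarrow\quad\theta_V(y)=\iota_V\circ a .
\end{equation}
If $v\nmid2$ and $V$ has a $G$-stable unimodular lattice at $v$, then $\theta_V(U(\Lambda_v))$ consists of classes of units \cite[\S92]{OM}, which are the unramified classes. The next lemma gives a substitute at $2$.

\begin{lem}\label{klein}
Let $v\mid2$ and let $E=\langle s,t\rangle$ be a Klein four group. Let $u\in M_n(R_v[E])$ satisfy $u^{\mathrm{T}}u=1$. Then the product of the spinor norms of the four matrices $\psi(u)\in O_n(R_v)$, for $\psi\in\mathrm{Hom}(E,\pm1)$, is an unramified class.
\end{lem}
\begin{proof}
This product is multiplicative in $u$. It is trivial if the entries of $u$ lie in $R_v[\langle s\rangle]$ or in $R_v[\langle t\rangle]$, since the factors then occur in equal pairs. Divide $u$ by its specialization at $t=1$, and then divide the result by its specialization at $s=1$. We are reduced to the case
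\[
u=1+(s-1)(t-1)X,\qquad X\in M_n(R_v).
\]
Three of the matrices $\psi(u)$ are then $1$, and the fourth is $g=1+4X$.

The relation $g^{\mathrm T}g=1$ gives $X+X^{\mathrm T}=-4X^{\mathrm T}X$, so $\mathrm{tr}(X)\in2R_v$. By Zassenhaus's formula \cite{Za}, an orthogonal matrix $g$ with $1+g$ invertible has spinor norm $\det((1+g)/2)$. In our case this is $\det(1+2X)\equiv1\bmod4$, and its square root generates an unramified extension.
\end{proof}

\begin{prop}\label{inj}
Suppose that $G$ has an abelian Sylow $2$-subgroup $D$. Then $\sigma$ is injective, and every central extension of $G$ by $\Z/2$ is a push-out of $\tG$.
\end{prop}
\begin{proof}
Let $D_0\subset D$ be a subgroup such that $E=D/D_0$ is a Klein four group. Let $V=K[G/D_0]$, with the cosets as an orthonormal basis. The group $E$ acts freely on $G/D_0$ on the right, so $R_v[G/D_0]\simeq R_v[E]^n$, and $U(\Lambda_v)$ acts by matrices as in Lemma \ref{klein}. The four eigenspaces of $E$ are mutually orthogonal, and each is isometric to the standard space $K_v^n$.

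It follows that $\theta_V(U(\Lambda_v))$ consists of unramified classes for every finite $v$. The classes in $\theta_V(U(K))$ are totally positive, since $V$ is positive definite at the real places. So $\theta_V$ induces a homomorphism $\CU(\Lambda)\to W(K,\mu_2)$. By \eqref{thetaV}, its composite with $\sigma$ is the map induced by $\iota_V$.

Pushing out $\tG$ gives a homomorphism $\mathrm{Hom}(Z,\pm1)\to H^2(G,\Z/2)$, which is injective by \eqref{Z}. It sends $\iota_V$ to the Stiefel--Whitney class $w_2(V)$. Indeed, the map $[\tG,\tG]\subset S\to\Spin(V)$ shows that the two classes agree on $[G,G]$, which has odd index in $G$. Both assertions will therefore follow if the classes $w_2(V)$ span $H^2(G,\Z/2)$.

Corestriction $H^2(D,\Z/2)\to H^2(G,\Z/2)$ is surjective. It kills the reductions of integral classes, because $H^2(G,\Z)$ has odd order; in particular it kills the squares of classes of degree one. As $D$ is abelian, $H^2(D,\Z/2)$ is spanned by these reductions and by the products $xy$ of linearly independent classes $x,y\in H^1(D,\Z/2)$.

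For such a pair put $D_0=\ker x\cap\ker y$. The virtual representation $\mathbb R[D/D_0]-4$ of $D$ has dimension zero, trivial determinant, and $w_2=x^2+xy+y^2$. For virtual representations of dimension zero and trivial determinant, $w_2$ transforms induction into corestriction \cite[\S2]{De}. Moreover four times a representation has $w_1=w_2=0$. Hence
\[
w_2(K[G/D_0])=\mathrm{cor}(x^2+xy+y^2)=\mathrm{cor}(xy).\qedhere
\]
\end{proof}

\section{Proof of Theorems}

\subsection{Classification and self-dual bases}

\begin{proof}[Proof of Theorem \ref{C}]
The resolvends constructed in the proof of Theorem \ref{formula} give isometries over $K$ and over each $R_v$. Since $\sigma$ takes values of order at most $2$, we can use the same odd integer $m$ for $B$ and $B'$.

If the forms are isometric, then the modules are isomorphic and $\phi(B)=\phi(B')$. So $\sigma(w(B))=\sigma(w(B'))$ by Theorem \ref{formula}.

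Conversely, suppose that both conditions hold. Then $\phi(B)\phi(B')^{-1}$ has odd order by Theorem \ref{formula}, and it has $2$-power order by Proposition \ref{two}. So it is trivial, and we conclude by \eqref{dict}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $b$ generates a self-dual normal integral basis. The discriminant of $N/K$ is then trivial and the trace form is positive definite at the real places, so $N/K$ is unramified.

If $K$ were totally real, then so would be $N$. The equation $\Tr(b^2)=1$, with $[N:K]>1$, would force all conjugates of the non-zero algebraic integer $b$ to have absolute value less than $1$, which is impossible.

Let $r$ be the resolvend of $b$ and let $\chi:G\to\{\pm1\}$ be a character. From $r\bar r=1$ we get $\chi(r)=\pm1$. The relation $\om{\chi(r)}=\chi(r)\chi(\rho(\omega))$ then shows that $\chi$ is trivial. So (1) is necessary.

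Given (1), the criterion is Theorem \ref{C} with $B=O_N$ and $B'=A$. The last assertions follow from Corollary \ref{free} and from the definition of $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{inj}, condition (3) says that $\rho$ has an unramified lift to $\tG$. The central extensions of $G$ by $\Z/2$ are the push-outs of $\tG$, and $\tG$ is the fiber product of its push-outs along a basis of $\mathrm{Hom}(Z,\pm1)$. This proves the first assertion.

For the given $q$, the group $PSL_2(\mathbb F_q)$ is perfect and its Sylow $2$-subgroups are Klein four groups. Its only non-split central extension by $\Z/2$ is $SL_2(\mathbb F_q)$, and any lift of $\rho$ to this group is surjective.
\end{proof}

\subsection{Non-vanishing of the obstruction}

\begin{proof}[Proof of Theorem \ref{D}]
Choose $z\in Z$ with $z\neq1$. There is an absolutely irreducible orthogonal representation $V$ with $\iota_V(z)=-1$. Put $H=[G,G]$ and $\widetilde H=[\tG,\tG]$.

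\textbf{Step 1: a cover of curves.} The transfer $\tG\to\widetilde H^{ab}$ kills $z$, since $z\in[\tG,\tG]$. On the other hand it sends the central element $z$ to $z^{[G:H]}=z$. Thus $z$ is a product of commutators $[\alpha_1,\beta_1]\cdots[\alpha_n,\beta_n]$ in $\widetilde H$. After inserting trivial commutators, we may assume that the $\alpha_i$ and $\beta_i$ generate $\widetilde H$.

Riemann's existence theorem now gives a connected $\widetilde H$-cover $\widetilde Y\to X$ of smooth projective curves over $\mathbb Q^c$, where $X$ has genus $n$. This cover is branched at a single point $Q$, with inertia group $\langle z\rangle$. The $H$-cover $Y=\widetilde Y/Z\to X$ is \'etale. The double cover $Y'=\widetilde Y/\ker\iota_V\to Y$ is branched exactly at the points above $Q$.

Choose a non-constant function $f$ on $X$ which vanishes at $Q$, has all its poles of even order, and is unramified above $1$. A suitable scalar multiple of a square will do. Choose a totally imaginary number field $K_0$ over which $V$ and all these objects are defined, and over which all points of $\widetilde Y$ above $f=1$ are rational.

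Let $\Sigma$ be a finite set of primes of $K_0$ containing those above $2$, and let $O$ be the ring of $\Sigma$-integers. For $\Sigma$ large enough, the following hold over $O$:
\begin{itemize}
\item $V$ has a $G$-stable unimodular lattice;
\item $X$ has a smooth projective model $\mathcal X$, and $Y$ extends to a finite \'etale cover $\mathcal Y$ of $\mathcal X$;
\item $f$ extends to a finite flat map $\mathcal X\to\mathbb P^1_O$, and $f^*(\infty)$ is twice a Cartier divisor;
\item locally on $\mathcal Y$, the cover $Y'$ is obtained by taking the square root of an equation of the inverse image of $\mathcal Q$, where $\mathcal Q$ is the closure of $Q$.
\end{itemize}

\textbf{Step 2: specialization.} By Chebotarev's theorem there are infinitely many principal primes $\mathfrak l=(\lambda)$ of $K_0$ outside $\Sigma$ with $\lambda$ as close to $1$ as we wish at the primes of $\Sigma$. Fix one, with $\lambda$ a square at these primes. Choose an integer $t_0$ of $K_0$ such that:
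\begin{itemize}
\item $t_0$ is close to $1$ at the primes of $\Sigma$;
\item $t_0$ is a quadratic non-residue modulo $\mathfrak l$;
\item the fiber of $Y\to\mathbb P^1$ above $t=t_0/\lambda$ is the spectrum of a field $N$.
\end{itemize}
This is possible because a thin set cannot contain an arithmetic progression \cite[3.4]{Se2}. Let $x$ be the point of $X$ above $t$ and put $K=K_0(x)$. Then $N/K$ is Galois with group $H$. The fiber of $\widetilde Y$ above $x$ gives a lift $\tilde\rho:\Omega_K\to\widetilde H$.

Since $t$ is close to $1$, the extension $N/K_0$ is split at the primes of $\Sigma$. At the other primes $N/K$ is unramified, because $\mathcal Y\to\mathcal X$ is \'etale. Let $B$ be the ring of integers of the $G$-Galois algebra induced from $N$. By Corollary \ref{free} it has a normal integral basis. We shall prove that $\sigma(w(B))\neq1$.

\textbf{Step 3: an ideal class.} Let $O'$ be the integral closure of $O$ in $K$. Taking the valuations of $\theta_V$ at the primes of $O'$ defines a homomorphism
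\[
\CU(R[G])\to\mathrm{Cl}(O')/\mathrm{Cl}(O')^2 .
\]
By \eqref{thetaV}, it sends $\sigma(w(B))$ to the product of the primes $v$ at which $\iota_V\circ a_v$ is ramified. On the inertia group we have $a_v=\tilde\rho$. So, by the local description of $Y'$, these are the primes which occur to an odd power in the ideal $\mathfrak b=x^*\mathcal Q$ of $O'$. It remains to show that the class of $\mathfrak b$ is not a square.

The fiber of $\mathcal X$ above the section $(t_0:\lambda)$ is the spectrum of an $O$-order in $K$. In this order $\mathcal Q$ defines an invertible ideal with quotient $O/t_0O$, because $f$ maps $\mathcal Q$ isomorphically onto the zero section. Hence
\[
N_{K/K_0}(\mathfrak b)=t_0O .
\]

The element $t=f(x)$ has a simple pole at $\mathfrak l$, and $f^*(\infty)$ is divisible by $2$. So every prime of $K$ above $\mathfrak l$ has even ramification index. Consequently $K(\sqrt\lambda)/K$ is unramified everywhere and split above $\Sigma$, and its Artin symbol is a character of $\mathrm{Cl}(O')/\mathrm{Cl}(O')^2$. The value of this character on $\mathfrak b$ is the Artin symbol of $t_0O$ in $K_0(\sqrt\lambda)/K_0$. By Hilbert reciprocity this is
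\[
\prod_{v\neq\mathfrak l}(t_0,\lambda)_v=(t_0,\lambda)_{\mathfrak l}=-1 .
\]
So $\sigma(w(B))\ne1$, and by Theorem \ref{C} there is no self-dual normal integral basis. Since $\mathfrak l$ ramifies in $K/K_0$, varying $\mathfrak l$ gives infinitely many fields $K$. If $G$ is perfect, then $H=G$ and $B=O_N$.
\end{proof}

\subsection{The integral Hasse principle}

\begin{proof}[Proof of Theorem \ref{E}]
\emph{(1) implies (2).} Here $G=\tG=[\tG,\tG]\subset S(K)$. Let $\rho$ and $\rho'$ be the homomorphisms attached to $L$ and $L'$, and identify both algebras with spaces of resolvends. Let $X$ be the twisted form of $S$ whose points over an extension $F$ of $K$ are
\[
X(F)=\{y\in S(F^c)\mid\om y=\rho(\omega)^{-1}y\rho'(\omega)\}.
\]
It is a left torsor under the inner twist $S_\rho$ of $S$. Right multiplication by a point of $X(F)$ is an isometry $L\otimes F\to L'\otimes F$.

We claim that $X(K_v)$ is non-empty for every place $v$, and that for finite $v$ it contains a point $y_v$ which maps $O_{L,v}$ onto $O_{L',v}$. If $v$ is infinite, or ramified in one of the algebras, then $\rho'=g^{-1}\rho g$ on $\Omega_v$ for some $g\in G$. We take $y_v=g$, which is even an isomorphism of algebras. At the other places $\rho$ and $\rho'$ are unramified, and $G\subset S^\circ$ by Lemma \ref{key}. So Lemma \ref{lang}(1) gives integral unitary resolvends $r,r'$ in $S^\circ$, and we take $y_v=r^{-1}r'$. This proves the claim.

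By (K2) for $S_\rho$ there is a point $y_0\in X(K)$. It maps $O_{L,v}$ onto $O_{L',v}$ for almost all $v$, and for these $v$ we replace $y_v$ by $y_0$. Then $(y_vy_0^{-1})\in S_\rho(\A)$. The stabilizer of the lattices $O_{L,v}$ is open in $S_\rho(\A)$. By (K3) there is $s\in S_\rho(K)$ such that $sy_0y_v^{-1}$ stabilizes $O_{L,v}$ for every $v$. Then $sy_0$ is an isometry $O_L\to O_{L'}$.

For the last assertion of the theorem, only (K3) needs to be checked, and we may assume that $K$ is totally real. At some real place $v$, complex conjugation has image $c\neq1$ in $G$. As $G$ is simple, $c$ has both eigenvalues $1$ and $-1$ in every non-trivial irreducible representation. So $S_\rho(K_v)$ is a product of groups $SU(a,b)$, $Sp(a,b)$ and $\Spin(a,b)$ with $ab\neq0$, and these have no compact factor.

\emph{(2) implies (3).} Take $L'$ to be the split algebra.

\emph{(3) implies (1).} If $G$ is perfect and not spin, then (3) fails by Theorem \ref{D}. Suppose that $G$ is not perfect. Choose a character $\chi$ of $G$ of prime order $p$, and an element $g$ of $p$-power order $n$ with $\chi(g)\ne1$. Let $K_0=\mathbb Q(\mu_{4n})$. By Chebotarev's theorem there are prime elements $\lambda_1,\lambda_2$ of $K_0$ which are prime to $p$, are $n$-th powers at the primes above $p$, and are such that $\lambda_2$ is a primitive root modulo $\lambda_1$. Put
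\[
K=K_0\bigl(\sqrt[n]{\lambda_1\lambda_2}\bigr),\qquad N=K\bigl(\sqrt[n]{\lambda_1}\bigr)=K\bigl(\sqrt[n]{\lambda_2}\bigr).
\]
Then $N/K$ is unramified and cyclic of degree $n$. We have $\lambda_1R=\mathfrak L^n$ for a prime $\mathfrak L$ whose Frobenius in $N/K$ has order $n$. So the class of $\mathfrak L$ has order $n$.

Identify $\mathrm{Gal}(N/K)$ with $\langle g\rangle$ and induce $N$ to $G$. Suppose that the resulting algebra has a normal integral basis, with resolvend $r$. Then $\chi(r)$ is a unit by \eqref{M}, and by Kummer theory it has the form $c\lambda_1^{j/p}$ with $c\in K^\times$ and $p\nmid j$. This makes $\mathfrak L^{jn/p}$ principal, a contradiction.
\end{proof}

\section{Grothendieck groups of local Hopf orders}

In this section $K$ is a finite extension of $\mathbb Q_p$, with valuation ring $R$, uniformizer $\pi$ and residue field $k$. Let $G$ be a $p$-group which is split by $K$, and let $G_1$ be its center. For a character $\psi$ of $G_1$, let $e_\psi\in K[G_1]$ be the corresponding idempotent, and let $d_\psi$ be the least degree of an irreducible character of $G$ above $\psi$. Put
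\[
\Lambda=\prod_\psi\Lambda_\psi,\qquad\Lambda_\psi=e_\psi R[G].
\]
This order is generated by $G$ and the central idempotents $e_\psi$. It is a Hopf order, because
\[
\Delta(e_\psi)=\sum_{\psi_1\psi_2=\psi}e_{\psi_1}\otimes e_{\psi_2},\qquad\bar e_\psi=e_{\psi^{-1}},\qquad\varepsilon(e_\psi)\in\{0,1\}.
\]

\begin{prop}\label{swan}
We have $\ker\varphi_\Lambda\simeq\bigoplus_\psi\Z/d_\psi\Z$.
\end{prop}
\begin{proof}
We treat one factor $\Lambda_\psi$, and write $d=d_\psi$. As a quotient of $R[G]$, the ring $\Lambda_\psi$ is local with residue field $k$. By the localization sequence \cite[(38.56)]{CR}, the kernel of $\varphi_{\Lambda_\psi}$ is generated by $[k]$.

Let $V_i$ be the simple $K\Lambda_\psi$-modules and choose a lattice $L_i$ in each. Their dimensions are powers of $p$, so they are all divisible by $d$. If $\dim V_i=d$, then
\[
d[k]=[L_i]-[\pi L_i]=0 .
\]

Now let $M$ be any $\Lambda_\psi$-lattice, and choose an isomorphism $\alpha:KM\to\bigoplus V_i^{n_i}$. Let $\ell(M)\in\Z/d\Z$ be the valuation of the module index $[\bigoplus L_i^{n_i}:\alpha M]$. An automorphism $(g_i)\in\prod GL_{n_i}(K)$ of $\bigoplus V_i^{n_i}$ has determinant $\prod\det(g_i)^{\dim V_i}$ over $K$, and the valuation of this is divisible by $d$. So $\ell(M)$ does not depend on $\alpha$.

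By choosing $\alpha$ compatibly with an exact sequence of lattices, we see that $\ell$ is additive. Since $G_0(\Lambda_\psi)$ is also the Grothendieck group of lattices \cite[\S38]{CR}, we obtain a homomorphism $\ell:G_0(\Lambda_\psi)\to\Z/d\Z$. It takes $[k]=[\Lambda_\psi]-[\mathrm{rad}\,\Lambda_\psi]$ to $-1$. Hence $[k]$ has order exactly $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{F}]
If $G$ is not abelian, then $G_1\cap[G,G]\neq1$. A character $\psi$ which is non-trivial on this subgroup has $d_\psi>1$, and so $\ker\varphi_\Lambda\neq0$.
\end{proof}

For a non-abelian group of order $p^3$ the kernel is $(\Z/p\Z)^{p-1}$. For the extraspecial groups of order $p^{2n+1}$ it is $(\Z/p^n\Z)^{p-1}$. So the finite $p$-group which appears in \cite{CT} as the kernel of $\varphi_\Lambda$ can have arbitrarily large exponent.

\end{document}
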